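\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\newcommand{\Real}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\dott}{\,\cdot\,}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Global solutions of the SGN equations]{Global weak solutions and Lipschitz stability for the Serre--Green--Naghdi equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 35Q35, 35D30; Secondary: 35B35, 76B15}
\keywords{Serre--Green--Naghdi equations, global weak solution, dry zone, Wasserstein metric, Lipschitz stability}

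\begin{abstract}
We study the Cauchy problem on the line for the classical Serre--Green--Naghdi (SGN) equations, with neither surface tension nor viscosity. We prove that a global weak solution with nonincreasing energy exists for initial data of arbitrary size. The class of data contains the usual Sobolev data and also allows jumps and bounded dry zones. The solution keeps the spatial regularity of the data outside a compact set of water columns of zero mass. We also prove a Lipschitz estimate, in a metric of Wasserstein type, between any such solution and any regular one. In particular, for regular data the solution is unique until the depth first vanishes. The proofs rest on the pseudo inverse of the mass distribution and on the positivity of the pressure.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the Cauchy problem on the line for the Serre--Green--Naghdi (SGN) equations \cite{Serre,GN}
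\begin{equation}\label{eq:SGN}
h_t+(hu)_x=0,\qquad (hu)_t+(hu^2+p)_x=0,\qquad p=h^2(1+\ddot h).
\end{equation}
Here $h\ge0$ is the depth of a layer of water over a flat bottom, $u$ is its mean horizontal velocity, and a dot denotes $\partial_t+u\partial_x$. In physical units $p=\frac12gh^2+\frac13h^2\ddot h$. We have scaled the constants away, and we assume that $h\to1$ as $\abs x\to\infty$. Smooth solutions conserve the energy
\begin{equation}\label{eq:energy}
E=\int_\Real\Big(\frac12hu^2+\frac12hw^2+(h-1)^2\Big)dx,\qquad w=\dot h=-hu_x .
\end{equation}
The energy controls no derivative of $h$. However small it is, it allows $h$ to be arbitrarily large or to vanish, and where $h$ is small it says very little about $u_x$.

The Camassa--Holm (CH) equation is a unidirectional reduction of \eqref{eq:SGN}, see \cite{CL}, and the Hunter--Saxton (HS) equation is in turn the high-frequency limit of the CH equation. For these two equations the global theory is well developed. Solutions were continued past wave breaking in \cite{BC1,BC2,HR}, and a Lipschitz metric for the HS equation was found in \cite{BHR}. Carrillo, Grunert, and Holden \cite{CGH} then observed that the HS equation becomes a linear system of ordinary differential equations when it is written in terms of the pseudo inverse of the transported energy measure. This gave them an explicit solution formula and a Lipschitz metric of Wasserstein type. They later extended the metric to the CH equation \cite{CGH2}.

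Much less is available for the full system \eqref{eq:SGN}. For positive depth it is locally well-posed \cite{Li,AL,Isr}, and Inci \cite{Inci} showed that $(h-1,u)\in H^s(\Real)\times H^{s+1}(\Real)$ with $s>1/2$ suffices. Lannes and M\'etivier \cite{LM} solved the problem with a shoreline locally in time. Bae and Granero-Belinch\'on \cite{BG} showed that certain smooth data which touch the bottom have no global smooth solution. Global solutions have been obtained after adding a regularizing term, and then for small data. Kazerani \cite{Kaz} added viscosity. Guelmame \cite{Gue}, in the work closest to ours, added surface tension and constructed global weak solutions of small energy. Surface tension puts $h-1$ in $H^1(\Real)$, and smallness then keeps $h$ away from zero. Neither bound holds for \eqref{eq:SGN}. We know of no earlier global existence theorem for \eqref{eq:SGN}, even for small data; see also the discussion in \cite{LSSW}.

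Our purpose is to prove such a theorem for data of any size, together with a Lipschitz estimate in the spirit of \cite{CGH}.

We first fix the notion of solution. With $r=p/h$, the equations take the first-order form (cf.~\cite{BMSS})
\begin{subequations}\label{eq:weak}
\begin{align}
h_t+(hu)_x&=0,\label{eq:weak1}\\
(hu)_t+(hu^2+hr)_x&=0,\label{eq:weak2}\\
(hw)_t+(huw)_x&=r-h,\label{eq:weak3}
\end{align}
\end{subequations}
where $w=-hu_x$. A \emph{weak solution} consists of functions $h\ge0$, $u$, $w$ and a nonnegative Radon measure $r$ on $[0,\infty)\times\Real$. The wet set $\{h>0\}$ must be relatively open and carry $r$. On this set $h$ must be continuous and $w=-hu_x$. Finally, \eqref{eq:weak} must hold, with the usual initial terms, against all test functions in $C_c^\infty([0,\infty)\times\Real)$. Thus the balance laws hold across the dry set as well, with no defect terms.

Let us explain the approach, assuming for the moment that $h$ is smooth and positive. The transported measure is now the mass $h\,dx$. Let $F_x=h$, $F_t=-hu$, $F(0,0)=0$, and introduce the pseudo inverse
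\begin{equation*}
\chi(t,\eta)=\sup\{x\mid F(t,x)<\eta\}.
\end{equation*}
We think of $\eta$ as the label of a column of water. The functions $(U,H,W,P)=(u,h,w,p)(t,\chi)$ satisfy
\begin{subequations}\label{eq:lag}
\begin{align}
\chi_t&=U, & U_t&=-P_\eta,\label{eq:lag1}\\
H_t&=W, & W_t&=\frac{P}{H^2}-1,\label{eq:lag2}\\
\chi_\eta&=\frac1H, & U_\eta&=-\frac{W}{H^2}.\label{eq:lag3}
\end{align}
\end{subequations}
Differentiating the last equation in time, we find
\begin{equation}\label{eq:ell}
-P_{\eta\eta}+\frac{P}{H^4}=\frac1{H^2}+\frac{2W^2}{H^3},
\end{equation}
and hence $P>0$. So $W+t$ is nondecreasing: no column falls faster than it would in free fall. We use this in three ways.

First, the energy at times $0$ and $T$ bounds $\int_0^TPH^{-2}dt$, and with it the \emph{impulse}
\begin{equation*}
I(t,\eta)=\int_0^tP(s,\eta)\,ds .
\end{equation*}
The impulse is monotone in $t$, and $I_\eta=U_0-U$ is bounded in $L^2$. It is therefore compact, and it determines every column through \eqref{eq:lag2}. This replaces the missing derivative of $h$.

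Second, a column that reaches the bottom does so with bounded speed, so that $\int dt/H=\infty$. Since $\int d\eta/H$ is a length, this can only happen to a set of columns of zero mass.

Third, the pressure feeds the horizontal motion only by slowing down falling columns, and the energy that these can give up is limited by their initial speed. This prevents $hu^2$ from concentrating near the dry set.

The paper has two main results. Theorem \ref{thm:existence} concerns data of finite energy that are continuous, together with $u_x$, on their wet set, and that tend to the state of rest at infinity. For all such data it gives a global weak solution with nonincreasing energy. At each time there is a compact null set of labels outside of which the depth is positive and the solution is as smooth in $x$ as the data. Theorem \ref{thm:main} compares any such solution $X=(\chi,U,H,W)$ with a regular solution $\bar X$, and states that
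\begin{equation*}
d(X(t),\bar X(t))\le C\,d(X(0),\bar X(0)).
\end{equation*}
The metric $d$ consists of the quadratic Wasserstein cost $\norm{\chi-\bar\chi}_{L^2}$, the $L^2$ distances between $U,H,W$ and $\bar U,\bar H,\bar W$, and a Hellinger term that detects dry zones. We do not prove uniqueness once the depth has vanished.

Several ingredients come from earlier work. The description of \eqref{eq:SGN} as a mechanical system of columns goes back to Miles and Salmon \cite{MS}. An elliptic equation for the pressure is used in numerical work, e.g., \cite{GNST}. Lemma \ref{lem:regular} is, apart from its continuation criterion, a variant of the local theory in \cite{Inci}. Measure-valued reactions are familiar from motion in a convex set \cite{Sch} and from the Wasserstein approach to sticky particles \cite{NS,BGSW}. The proof of Theorem \ref{thm:main} adapts the relative energy method \cite{Daf}.

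\section{Global solutions and Lipschitz stability for the Serre--Green--Naghdi equations}

We start with an example in which the pressure is a measure.

\begin{example}\label{ex:collision}
Let $\alpha>0$, $h_0=1$, and $u_0=-\alpha\sgn(x)e^{-\abs x}$, so that $w_0=-\alpha e^{-\abs x}$ for $x\ne0$. Two bodies of water collide at the origin. Then
\begin{equation*}
h=1,\quad u=w=0\quad\text{for $t>0$},\qquad r=dx\,dt+\alpha e^{-\abs x}dx\,\delta_0(dt)
\end{equation*}
solves \eqref{eq:weak}. The impulse is $I=t+\alpha e^{-\abs\eta}$ for $t>0$. It stops the fluid at once, and the energy $\alpha^2$ is lost. The same impulse, applied to water at rest, sets it in motion with velocities $-u_0$ and $-w_0$. So some restriction on the energy is needed before one can ask for uniqueness.
\end{example}

From now on $\norm{\dott}$ is the norm of $L^2(\Real)$, and $f_\pm=\max(\pm f,0)$. Integrals $\int_0^tf\,dI$ are Riemann--Stieltjes integrals in time, with $f$ continuous. The initial data belong to the following set.

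\begin{definition}
The set $\D$ consists of all pairs $(h,u)$ for which there is an open set $\Omega\subset\Real$ with bounded complement such that
\begin{enumerate}[(i)]
\item $h\in C(\Omega)$, $h>0$ on $\Omega$, $u\in C^1(\Omega)$, and $h=u=0$ outside $\Omega$;
\item $(h,u_x)\to(1,0)$ as $\abs x\to\infty$;
\item the energy \eqref{eq:energy} is finite, where $w=-hu_x$ on $\Omega$ and $w=0$ outside $\Omega$.
\end{enumerate}
We call $(h,u)$ regular if $\Omega=\Real$.
\end{definition}

Data with $(h-1,u)\in H^s(\Real)\times H^{s+1}(\Real)$, $s>1/2$, and $h>0$ are regular. A jump is accommodated by leaving the point of discontinuity out of $\Omega$. Nothing but finite energy is required near $\partial\Omega$.

Given $(h_0,u_0)\in\D$ with wet set $\Omega_0$, put
\begin{equation*}
F_0(x)=\int_0^xh_0(y)\,dy,\qquad \chi_0(\eta)=\sup\{x\mid F_0(x)<\eta\},\qquad O=F_0(\Omega_0).
\end{equation*}
The complement of $O$ is a compact null set, and $\chi_0\colon O\to\Omega_0$ is a $C^1$ diffeomorphism. The functions $(U_0,H_0,W_0)=(u_0,h_0,w_0)\circ\chi_0$ are continuous on $O$ and satisfy \eqref{eq:lag3} there.

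For any $X=(\chi,U,H,W)$ such that $\nu=\chi_\eta-1/H$ is a nonnegative measure, we define the energy measure and the energy by
\begin{equation}\label{eq:e}
e=\Big(\frac12U^2+\frac12W^2+\frac{(H-1)^2}{H}\Big)d\eta+\nu
=\Big(\frac12U^2+\frac12W^2+H-2\Big)d\eta+\chi_\eta
\end{equation}
and $E=e(\Real)$. For the initial data, $\nu_0$ is carried by $\Real\setminus O$, and its mass is the length of $\Real\setminus\Omega_0$. Hence this energy agrees with \eqref{eq:energy}. We denote it by $E_0$.

We next consider a single column driven by a given impulse.

\begin{lemma}\label{lem:column}
Let $H_0>0$, $W_0\in\Real$, and let $I$ be nondecreasing on $[0,\infty)$ with $I(0)=0$.
\begin{enumerate}[(i)]
\item The equations
\begin{equation}\label{eq:column}
H(t)=H_0+\int_0^tW\,ds,\qquad W(t)=W_0-t+\int_0^tH^{-2}dI
\end{equation}
have a unique solution with $H>0$ on a maximal interval $[0,t_*)$. If $t_*<\infty$, then $\int_0^{t_*}dt/H=\infty$.
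\item Suppose that $(H_0^n,W_0^n)\to(H_0,W_0)$ and $I^n\to I$ pointwise, and let $T<t_*$. Then $t_*^n>T$ for large $n$. On $[0,T]$ we have $H^n\to H$ uniformly, and $W^n\to W$ pointwise and boundedly.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $Z=W-I/H^2$. An integration by parts shows that \eqref{eq:column} is equivalent to
\begin{equation}\label{eq:Z}
H_t=Z+\frac{I}{H^2},\qquad Z_t=-1+\frac{2I}{H^3}\Big(Z+\frac I{H^2}\Big),\qquad (H,Z)(0)=(H_0,W_0).
\end{equation}
The right-hand sides are smooth functions of $(H,Z,I)$ for $H>0$, and $I$ is locally bounded and measurable. This gives existence and uniqueness. Since $I^n$ is bounded on $[0,T]$ and converges in $L^1(0,T)$, Gronwall's inequality gives (ii).

As long as $H\ge c>0$, we have $W_0-t\le W\le W_0+I/c^2$. Thus, if $t_*<\infty$, then $H(t_k)\to0$ along some sequence $t_k\uparrow t_*$. The lower bound on $W$ yields $H(t)\le(\abs{W_0}+t_*)(t_*-t)$, and the integral diverges.
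\end{proof}

A whole solution can now be described by one monotone function.

\begin{definition}
Let $(h_0,u_0)\in\D$. An impulse is a function $I(t,\eta)$ that vanishes for $t=0$, is nondecreasing in $t$, and is continuous in $\eta$ with $I_\eta(t,\dott)\in L^2(\Real)$. It defines $X=(\chi,U,H,W)$ through
\begin{equation*}
U=U_0-I_\eta,\qquad \chi=\chi_0+\int_0^tU\,ds,
\end{equation*}
and through \eqref{eq:column} for $\eta\in O$ and $t<t_*(\eta)$. The impulse is admissible on $[0,T]$ if
\begin{enumerate}[(i)]
\item $t_*(\eta)>T$ for almost every $\eta$;
\item $\nu(t)=\chi_\eta(t)-1/H(t)$ is a nonnegative measure for all $t\le T$;
\item $E(t)\le E_0$ for all $t\le T$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:bounds}
Let $I$ be admissible on $[0,T]$, and put $V=\abs{W_0}+\abs{W(T)}+T$. For almost every $\eta$ and all $t\le T$,
\begin{equation}\label{eq:V}
\abs W\le V,\quad H\le H_0+TV,\quad \int_0^TH^{-2}dI\le V,\quad \int_0^TH^{-1}dI\le\big(I(T)V\big)^{1/2}.
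\end{equation}
Moreover, with a constant depending only on $T$ and on an upper bound for $E_0$,
\begin{equation}\label{eq:Ibound}
I(t,\eta)\le C\qquad\text{and}\qquad\norm{I(t,\dott)-t}\le C,\qquad t\le T.
\end{equation}
\end{lemma}

\begin{proof}
The function $W+t$ is nondecreasing, and its increment over $[0,T]$ is $\int_0^TH^{-2}dI$. This and the Cauchy--Schwarz inequality give \eqref{eq:V}. It follows that $I(T)\le(H_0+TV)^2V$. The energy bounds the integral of $H_0+V$ over any interval of unit length. Hence each such interval contains a point where $I(T)\le C$. Since $\norm{I_\eta(T)}=\norm{U_0-U(T)}\le C$, the first bound in \eqref{eq:Ibound} follows.

Let $A$ be the set of labels for which $\sup_{t\le T}\abs{H-1}>1/2$. As $\abs{H-1}\le\abs{H_0-1}+\int_0^T\abs Wdt$, the energy gives $\abs A\le C$. From $dI=H^2(dW+ds)$ we get
\begin{equation*}
I(t)-t=\big[H^2W\big]_0^t+\int_0^t(H^2-1-2HW^2)\,ds .
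\end{equation*}
Outside $A$ this identity and the bound $I\le C$ imply
\begin{equation*}
\abs{I(t)-t}^2\le C\Big(W(t)^2+W_0^2+\int_0^T\Big(\frac{(H-1)^2}{H}+W^2\Big)ds\Big).
\end{equation*}
Integration in $\eta$ proves the second bound.
\end{proof}

For regular data the system \eqref{eq:lag} is an ordinary differential equation in a Banach space. Let $B=C_0(\Real)\cap L^2(\Real)$ and $B_2=\{f\mid f,f',f''\in B\}$.

\begin{lemma}\label{lem:regular}
For regular data, \eqref{eq:lag} has a unique solution on a maximal interval $[0,T^*)$ such that $\inf_\eta H>0$ and $(H-1,W,U,P-1)$ is a smooth function of $t$ with values in $B\times B\times B\times B_2$. This regular solution conserves the energy and satisfies $P\ge\min(1,\inf_\eta H^2)$. If $T^*<\infty$, then the infimum of $H$ over $[0,T^*)\times\Real$ is zero.
\end{lemma}

\begin{proof}
Let $H-1,W\in B$ with $\inf H>0$. By the Lax--Milgram lemma, $-\partial_\eta^2+H^{-4}$ is an isomorphism from $B_2$ to $B$. So \eqref{eq:ell} defines $P-1\in B_2$ as a smooth function of $(H-1,W)$. This function is bounded and Lipschitz on sets where $\norm{H-1}_B$, $\norm W_B$, and $\sup 1/H$ are bounded. At a minimum of $P$, \eqref{eq:ell} gives $P\ge H^2$, which proves the lower bound.

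We solve \eqref{eq:lag2} in $B\times B$ and then integrate \eqref{eq:lag1}. By \eqref{eq:ell}, the relations \eqref{eq:lag3} persist. Conversely, \eqref{eq:lag} implies \eqref{eq:ell}, so the solution is unique. The energy is conserved because $e_t+((P-1)U)_\eta=0$.

In particular, $I=\int_0^tP\,ds$ is admissible on $[0,T]$ for every $T<T^*$. Suppose that $T^*<\infty$ and $H\ge c>0$. By \eqref{eq:Ibound} we have $W_0-t\le W\le W_0+C/c^2$. Hence $H-1$ and $W$ are bounded in $L^\infty$, and then also in $L^2$ by the energy. The solution therefore extends beyond $T^*$, a contradiction.
\end{proof}

To pass beyond $T^*$ we approximate the fluid by a finite chain of columns. Let $n,N\in\mathbb N$, $\delta=1/N$, and $M=nN$. For moving points $\chi_{-M}<\dots<\chi_M$, put
\begin{equation*}
U_j=\dot\chi_j,\qquad H_j=\frac{\delta}{\chi_{j+1}-\chi_j},\qquad W_j=\dot H_j,
\end{equation*}
where the dot now means $d/dt$. Consider the mechanical system with Lagrangian
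\begin{equation*}
\delta\sum_{j=-M}^M\frac12U_j^2+\delta\sum_{j=-M}^{M-1}\Big(\frac12W_j^2-\frac{(H_j-1)^2}{H_j}\Big).
\end{equation*}
Its kinetic energy is positive definite, and its conserved energy bounds all $U_j$, $H_j$, and $1/H_j$. So its solutions are global. Put $P_j=H_j^2(1+\dot W_j)$ for $-M\le j<M$, and $P_{-M-1}=P_M=1$. The Euler--Lagrange equations and the definition of $H_j$ give
\begin{equation}\label{eq:chain}
\dot U_j=-\frac{P_j-P_{j-1}}{\delta},\qquad \frac{U_{j+1}-U_j}{\delta}=-\frac{W_j}{H_j^2}.
\end{equation}
Differentiating the second equation, we obtain
\begin{equation*}
-\frac{P_{j+1}-2P_j+P_{j-1}}{\delta^2}+\frac{P_j}{H_j^4}=\frac1{H_j^2}+\frac{2W_j^2}{H_j^3},\qquad -M\le j<M .
\end{equation*}
Evaluating this at a smallest $P_j$ shows that all $P_j$ are positive. The quantities $e_j=\frac12U_j^2+\frac12W_j^2+(H_j-1)^2/H_j$ satisfy
\begin{equation}\label{eq:flux}
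\delta\dot e_j=(P_{j-1}-1)U_j-(P_j-1)U_{j+1}.
\end{equation}

Let $I_j=\int_0^tP_j\,ds$. We write $\chi^n,U^n,H^n,W^n,I^n,e^n$ for the step functions that take the values $\chi_j,U_j,\dots$ on the cell $[j\delta,(j+1)\delta)$, and $E^n$ for the energy of the chain. For each $\eta$ the functions $H^n$, $W^n$, $I^n$ satisfy \eqref{eq:column}. The proof of \eqref{eq:V} and of the first bound in \eqref{eq:Ibound} applies to them as it stands, with a difference quotient in place of $I_\eta$. We denote the corresponding function $V$ by $V^n$.

\begin{lemma}\label{lem:data}
Let $(h_0,u_0)\in\D$. One can choose $\delta=\delta_n\to0$ and initial values for the chains such that
\begin{equation}\label{eq:data}
(\chi^n_0,U^n_0,H^n_0,W^n_0)\to(\chi_0,U_0,H_0,W_0)\quad\text{locally uniformly on $O$}
\end{equation}
and $\limsup_nE^n\le E_0$. The sequences $\abs{U_0^n}^2$, $\abs{W_0^n}^2$, and $H_0^n$ are then equi-integrable on bounded intervals.
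\end{lemma}

\begin{proof}
We first approximate by regular data. Let $K=\Real\setminus\Omega_0$. Choose $C^1$ functions $\theta_n,\tilde\theta_n$ with values in $[0,1]$ that vanish near $K$, such that $\theta_n=1$ at distance at least $1/n$ from $K$, and $\tilde\theta_n=1$ near the support of $\theta_n$. Put
\begin{equation*}
u^{(n)}=\tilde\theta_nu_0,\qquad h^{(n)}=\theta_nh_0+(1-\theta_n)\varepsilon_n,\qquad 0<\varepsilon_n\le1/n .
\end{equation*}
The integrand $\frac12hu^2+\frac12h^3u_x^2+(h-1)^2$ of \eqref{eq:energy} is convex in $h$. So, if $\varepsilon_n$ is small enough, the energy of $(h^{(n)},u^{(n)})$ is at most
\begin{equation*}
\big(E_0-\abs K\big)+\int_\Real(1-\theta_n)\,dx+\frac1n=E_0+o(1).
\end{equation*}
We have $h^{(n)}-h_0\to0$ in $L^1(\Real)$, and on each compact subset of $\Omega_0$ the data are unchanged for large $n$. Hence the pseudo inverses and the other Lagrangian variables converge locally uniformly on $O$.

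For fixed $n$, sample the position and the velocity of these regular data at the labels $j\delta$. As $\delta\to0$, all four step functions converge uniformly on $[-n,n)$, and the energy of the chain tends to the energy contained in $[-n,n]$. Taking $\delta_n$ small enough, we obtain the first assertion.

Let $J$ be a compact interval with endpoints in $O$. Then $\int_Jd\eta/H_0^n\to\chi_{0,\eta}(J)$, and Fatou's lemma applies to the remaining terms of \eqref{eq:e}. Thus $\liminf_n e_0^n(J)\ge e_0(J)$. The same holds for the intervals outside $J$, so the bound on $E^n$ forces $e_0^n(J)\to e_0(J)$. Consequently the integrals of $\abs{U_0^n}^2$, $\abs{W_0^n}^2$, and $H_0^n$ over $J$ converge to those of their pointwise limits. By Scheff\'e's lemma, these functions converge in $L^1(J)$.
\end{proof}

We are now ready for the existence theorem. Given an impulse, we define the set of \emph{dry columns} at time $t$ by
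\begin{equation*}
S_t=(\Real\setminus O)\cup\{\eta\in O\mid t_*(\eta)\le t\}.
\end{equation*}

\begin{theorem}\label{thm:existence}
Let $(h_0,u_0)\in\D$. There is an impulse, admissible on every interval $[0,T]$, with the following properties.
\begin{enumerate}[(i)]
\item Each $S_t$ is compact and has measure zero, and
\begin{equation*}
\Omega=\{(t,\chi(t,\eta))\mid t\ge0,\ \eta\notin S_t\}
\end{equation*}
is relatively open in $[0,\infty)\times\Real$. Define $(h,u,w)(t,\chi)=(H,U,W)$ on $\Omega$, and $h=u=w=0$ elsewhere. Then $(h(t),u(t))\in\D$ for every $t\ge0$.
\item Together with a nonnegative Radon measure $r$, the functions $h,u,w$ form a global weak solution of the SGN equations with initial data $(h_0,u_0)$.
\item The energy is nonincreasing: $E(t)\le E(s)$ whenever $0\le s\le t$.
\item Suppose that $u_0$ is a limit of functions $\phi\in C_c^\infty(\Real)$ in the norm $\big(\int(h_0\phi^2+h_0^3\phi_x^2)\,dx\big)^{1/2}$. Then $r(\{t=0\})=0$, and $U(t)\to U_0$, $W(t)\to W_0$ in $L^2(\Real)$ as $t\to0$.
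\item If $(h_0,u_0)$ is of class $C^k\times C^{k+1}$ on $\Omega_0$, where $1\le k\le\infty$, then so is $(h(t),u(t))$ on its wet set, for every $t\ge0$.
\end{enumerate}
\end{theorem}

The hypothesis in (iv) rules out a collision at time zero, such as that of Example \ref{ex:collision}. It holds if $h_0$ is bounded and $u_0$ agrees on $\Omega_0$ with a function in $H^1(\Real)$. In particular it holds for all regular data.

\begin{proof}
We use the chains of Lemma \ref{lem:data}. Below, $T$ is arbitrary, and $C$ may depend on $T$ and the data, but not on $n$.

\smallskip
\emph{Step 1: The limit.} The backward difference quotient of $I^n$ equals $U_0^n-U^n$, which is bounded in $L^2$. Hence, for $t\le T$,
\begin{equation*}
0\le I^n\le C,\qquad\abs{I^n(t,\eta)-I^n(t,\eta')}\le C\big(\abs{\eta-\eta'}+\delta_n\big)^{1/2}.
\end{equation*}
We apply Helly's theorem in $t$ at each rational $\eta$, and pass to a diagonal subsequence. Then
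\begin{equation}\label{eq:Iconv}
I^n(t,\eta_n)\to I(t,\eta)\qquad\text{for all $t\ge0$, whenever $\eta_n\to\eta$.}
\end{equation}
The limit is an impulse. For each $t$ we have $U^n(t)\rightharpoonup U(t)$ and $\chi^n(t)\rightharpoonup\chi(t)$ weakly in $L^2_{\rm loc}$. Since $1/H^n$ is the difference quotient of $\chi^n$, it converges to $\chi_\eta$ in the sense of distributions. By \eqref{eq:data}, \eqref{eq:Iconv}, and Lemma \ref{lem:column}, if $\eta_n\to\eta\notin S_T$, then on $[0,T]$
\begin{equation}\label{eq:Hconv}
\begin{aligned}
H^n(\dott,\eta_n)&\to H(\dott,\eta)&&\text{uniformly,}\\
W^n(\dott,\eta_n)&\to W(\dott,\eta)&&\text{pointwise and boundedly.}
\end{aligned}
\end{equation}

\smallskip
\emph{Step 2: Almost no column dries.} For any bounded interval $J$ we have $\int_Jd\eta/H^n\le2\abs J+E^n$. By \eqref{eq:Hconv} and Fatou's lemma,
\begin{equation*}
\int_{J\cap O}\int_0^{\min(T,t_*(\eta))}\frac{dt}{H}\,d\eta\le T\big(2\abs J+E_0\big).
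\end{equation*}
By Lemma \ref{lem:column}, the inner integral is infinite when $t_*(\eta)\le T$. Thus $\abs{S_T}=0$. For each $t$, the functions $H^n(t)$ and $W^n(t)$ therefore converge almost everywhere. Fatou's lemma gives $\chi_\eta\ge1/H$. Each term in the last expression in \eqref{eq:e} is lower semicontinuous when tested with a nonnegative function in $C_c^\infty(\Real)$, so $E(t)\le E_0$. Hence $I$ is admissible.

\smallskip
\emph{Step 3: The wet columns.} Apply Lemma \ref{lem:column}~(ii) to $I(\dott,\eta)$ as $\eta$ varies. We find that $G=\{(t,\eta)\mid\eta\notin S_t\}$ is relatively open, that $H$ is continuous on $G$, and that $W(t,\dott)$ is continuous outside $S_t$.

By Lemma \ref{lem:bounds}, $I(t,\dott)-t$ belongs to $H^1(\Real)$, and so it tends to zero at infinity. The column with impulse $t$ and data $(1,0)$ stays at $(1,0)$. Hence Lemma \ref{lem:column}~(ii) also shows that $S_T$ is bounded, and that as $\abs\eta\to\infty$
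\begin{equation}\label{eq:far}
H(t,\eta)\to1\ \text{ uniformly for $t\le T$},\qquad W(t,\eta)\to0\ \text{ for each $t$.}
\end{equation}

Let $K$ be a compact interval disjoint from $S_T$. Since $\eta_n$ is arbitrary in \eqref{eq:Hconv}, we have $H^n\to H$ uniformly on $[0,T]\times K$. For the same reason $W^n$ is bounded on this set for large $n$, and $W^n(t)\to W(t)$ uniformly on $K$ for each $t$. By \eqref{eq:chain}, the difference quotients of $U^n$ are bounded on $[0,T]\times K$. In view of its $L^2$ bound, so is $U^n$. It follows that $U^n(t)\to U(t)$ uniformly on $K$ for each $t$, and that $\chi^n\to\chi$ uniformly on $[0,T]\times K$. In the limit, \eqref{eq:lag3} holds classically on $G$. In particular, $\nu(t)$ is carried by $S_t$.

The function $\chi$ is continuous on $G$, and it is strictly increasing in $\eta$. So $(t,\eta)\mapsto(t,\chi)$ is a homeomorphism from $G$ onto the relatively open set $\Omega$. Thus $h$ is continuous on $\Omega$, and \eqref{eq:lag3} gives $w=-hu_x$ there. It also gives
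\begin{equation}\label{eq:push}
\int_\Real f(x)h(t,x)\,dx=\int_\Real f(\chi(t,\eta))\,d\eta
\end{equation}
for every Borel function $f\ge0$. The dry set at time $t$ is bounded and has length $\nu(t)(\Real)$, so the energies \eqref{eq:energy} and \eqref{eq:e} agree. Together with \eqref{eq:far}, this proves (i).

\smallskip
\emph{Step 4: The horizontal kinetic energy does not concentrate.} Let $J$ be a compact interval whose interior contains $S_T$. We claim that
\begin{equation}\label{eq:Uconv}
U^n(t)\to U(t)\quad\text{in $L^2(J)$ for every $t\le T$.}
\end{equation}
Let $A$ be an open neighborhood of $S_T$ of small measure, with closure in the interior of $J$. By Step 3 there is an $R$ such that, for large $n$ and $t\le T$, we have $\abs{U_j}\le R$ at both endpoints of every cell whose closure meets $J\setminus A$. Put $\Phi(v)=\frac12(\abs v-R)_+^2$. Then $\Phi'$ is nondecreasing, has Lipschitz constant one, and vanishes on $[-R,R]$.

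We sum by parts over the cells in $J$. There are no boundary terms, and only cells contained in $A$ contribute. Using \eqref{eq:chain} and $P_j>0$, we find
\begin{align*}
\frac d{dt}\int_J\Phi(U^n)\,d\eta
&=\sum_jP_j\big(\Phi'(U_{j+1})-\Phi'(U_j)\big)\\
&\le\sum_{\text{cells in }A}P_j(U_{j+1}-U_j)_+
\le\int_A(W^n)_-(1+W^n_t)\,d\eta .
\end{align*}
For each column, the bound $W^n\ge W_0^n-T$ gives
\begin{equation*}
\int_0^t(W^n)_-(1+W^n_s)\,ds=\int_0^t(W^n)_-\,ds-\frac12\big[(W^n)_-^2\big]_0^t\le C\big(1+\abs{W_0^n}^2\big).
\end{equation*}
Therefore
\begin{equation*}
\int_J\Phi(U^n(t))\,d\eta\le C\int_A\big(1+\abs{U_0^n}^2+\abs{W_0^n}^2\big)d\eta,
\end{equation*}
where $C$ is independent of $A$ and $R$. By Lemma \ref{lem:data}, the right-hand side is small, uniformly in $n$, when $\abs A$ is small. Since $v^2\le4\Phi(v)+2R^2$, the sequence $\abs{U^n(t)}^2$ is equi-integrable on $J$. It converges almost everywhere by Step 3, and \eqref{eq:Uconv} follows.

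\smallskip
\emph{Step 5: The equations.} Define $r$ by
\begin{equation*}
\int\phi\,dr=\int_\Real\int_0^\infty\phi(t,\chi)H^{-2}\,dI\,d\eta .
\end{equation*}
The function $\chi(t,\dott)$ is monotone, and $\norm{\chi(t)-\chi_0}\le C$ for $t\le T$. So a test function $\phi$ of compact support involves only a bounded interval $J$ of labels. By Step 3, the same interval can be used for the chains when $n$ is large. By \eqref{eq:V}, both $r$ and $hr$ are Radon measures. They are carried by $\Omega$, since almost every column stays in $G$ for all time.

For such a column, $\phi(t,\chi)$ is Lipschitz in $t$, with derivative $\phi_t+U\phi_x$, and
\begin{equation*}
d(W\phi)=W(\phi_t+U\phi_x)\,dt+\phi\,(H^{-2}dI-dt).
\end{equation*}
Integrating in $t$ and $\eta$ and using \eqref{eq:push}, we obtain \eqref{eq:weak1} and \eqref{eq:weak3}.

For the momentum, \eqref{eq:chain} and a summation by parts yield
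\begin{equation*}
\Big[\int_JU^n\phi(s,\chi^n)\,d\eta\Big]_0^t
=\int_0^t\!\!\int_JU^n(\phi_t+U^n\phi_x)(s,\chi^n)\,d\eta\,ds
+\int_J\int_0^t\frac{\psi^n}{H^n}\,dI^n\,d\eta,
\end{equation*}
where $\psi^n$ is the mean of $\phi_x(s,\dott)$ over $[\chi_j,\chi_{j+1}]$. The terms with $U^n$ converge by \eqref{eq:Uconv}, Step 3, and the energy bound. For $\eta\notin S_T$, the function $\psi^n/H^n$ tends to $\phi_x(s,\chi)/H$ uniformly in $s$. Hence the inner integral in the last term converges, by \eqref{eq:Iconv} and the Helly--Bray theorem. By \eqref{eq:V} it is at most $C(V^n)^{1/2}$, which is bounded in $L^4(J)$. Vitali's theorem now gives, for every $t\le T$,
\begin{equation}\label{eq:mom}
\Big[\int U\phi(s,\chi)\,d\eta\Big]_0^t
=\int_0^t\!\!\int U(\phi_t+U\phi_x)(s,\chi)\,d\eta\,ds
+\int\!\!\int_0^t\frac{\phi_x(s,\chi)}{H}\,dI\,d\eta .
\end{equation}
For $t$ beyond the support of $\phi$ this is \eqref{eq:weak2}. We have proved (ii).

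\smallskip
\emph{Step 6: The energy.} We first show that no energy arrives from infinity. Fix $\varepsilon\in(0,1)$ and a partition $(t_k)$ of $[0,T]$ of mesh at most $\varepsilon$. Let $K$ be an interval of length $\varepsilon^{-2/3}$. If $K$ is far enough from the origin and $n$ is large, then \eqref{eq:far} and Step 3 give $H^n>1/2$ on $[0,T]\times K$, and $\abs{W^n(t_k)}<\varepsilon$ on $K$ for all $k$. As $W^n+t$ is monotone, $\abs{W^n}\le2\varepsilon$ on $[0,T]\times K$. On this set, \eqref{eq:chain} and the $L^2$ bound imply
\begin{equation*}
\abs{U^n}\le C\abs K^{-1/2}+C\varepsilon\abs K\le C\varepsilon^{1/3}.
\end{equation*}
Let $J\supset S_T$ have as its endpoints the midpoints of two such intervals, one on each side of the origin. From \eqref{eq:flux} and $I^n\le C$ we get, for $s\le t\le T$,
\begin{equation}\label{eq:noflux}
\limsup_n\int_J\big(e^n(t)-e^n(s)\big)\,d\eta\le C\varepsilon^{1/3}.
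\end{equation}

We pass to the limit in each term of \eqref{eq:e}. The integral of $\abs{U^n}^2$ converges by \eqref{eq:Uconv}. That of $H^n$ converges because $H^n\le H_0^n+TV^n$ is equi-integrable. That of $1/H^n$ converges to $\chi_\eta(J)$, because $\chi^n$ converges near the endpoints of $J$. For the remaining term we use $W_0^n-T\le W^n(s)\le W^n(t)+T$. Considering the cases $W^n(s)\ge T$ and $W^n(s)<T$ separately, we obtain
\begin{equation*}
W^n(t)^2-W^n(s)^2\ge-2TV^n-\big(\abs{W_0^n}+T\big)^2 .
\end{equation*}
The right-hand side is equi-integrable on $J$, so Fatou's lemma applies to the left-hand side. Thus \eqref{eq:noflux} yields $e(t)(J)-e(s)(J)\le C\varepsilon^{1/3}$. Letting $J\uparrow\Real$ and then $\varepsilon\to0$, we get (iii).

\smallskip
\emph{Step 7: The initial data.} Let $I^+=I(0+,\dott)$. As $t\downarrow0$, we have weakly in $L^2(\Real)$
\begin{equation*}
U(t)\rightharpoonup U^+=U_0-I^+_\eta,\qquad W(t)\rightharpoonup W^+=W_0+I^+/H_0^2 .
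\end{equation*}
Let $t\downarrow0$ in \eqref{eq:mom}, with $\phi$ independent of time on $[0,T]$. By \eqref{eq:V} and dominated convergence,
\begin{equation*}
\int(U^+-U_0)\,\phi(\chi_0)\,d\eta=\int(W^+-W_0)\,H_0\phi'(\chi_0)\,d\eta .
\end{equation*}
Under the hypothesis of (iv), the pair $(U_0,W_0)$ is a limit in $L^2\times L^2$ of pairs $(\phi(\chi_0),-H_0\phi'(\chi_0))$. It is therefore orthogonal to $(U^+-U_0,W^+-W_0)$.

On the other hand, $H(t)-H_0$ and $\chi(t)-\chi_0$ tend to zero in $L^2$. So the mass of the nonnegative measure $(H-2)\,d\eta+\chi_\eta$ is lower semicontinuous at $t=0$. The inequality $E(t)\le E_0$ then gives
\begin{equation*}
\limsup_{t\downarrow0}\big(\norm{U(t)}^2+\norm{W(t)}^2\big)\le\norm{U_0}^2+\norm{W_0}^2 .
\end{equation*}
Combined with the orthogonality, this shows that $(U^+,W^+)=(U_0,W_0)$ and that the convergence is strong. In particular $I^+=0$, and (iv) follows.

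\smallskip
\emph{Step 8: Regularity.} Under the hypothesis of (v), $H_0$ and $W_0$ are of class $C^k$ on $O$. Let $K$ be a compact interval disjoint from $S_T$. On $K$ we have
\begin{equation*}
I_{\eta\eta}=\frac W{H^2}-\frac{W_0}{H_0^2}.
\end{equation*}
Suppose that $H(t,\dott)$ and $W(t,\dott)$ are bounded in $C^j(K)$ for $t\le T$, where $j<k$. For $j=0$ this was shown in Step 3. Then $I(t,\dott)$ is bounded in $C^{j+2}(K)$. We differentiate the ordinary differential equation \eqref{eq:Z} with respect to the parameter $\eta$, and find that $H$ and $Z$ are bounded in $C^{j+1}(K)$. Hence so is $W=Z+I/H^2$. By induction, $H$ and $W$ are of class $C^k$ in $\eta$. By \eqref{eq:lag3}, $\chi$ and $U$ are of class $C^{k+1}$. This proves (v).
\end{proof}

We turn to the metric. For $X=(\chi,U,H,W)$ and $\bar X=(\bar\chi,\bar U,\bar H,\bar W)$, let
\begin{equation*}
d(X,\bar X)=\norm{\chi-\bar\chi}+d_{\rm Hel}(\chi_\eta,\bar\chi_\eta)+\norm{U-\bar U}+\norm{H-\bar H}+\norm{W-\bar W}\in[0,\infty].
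\end{equation*}
The first term is the quadratic Wasserstein cost of the monotone transport from $h\,dx$ to $\bar h\,dx$ that matches equal labels. The second is the Hellinger distance: if two measures have densities $f_1$ and $f_2$ with respect to a measure $\lambda$, then their distance is $\big(\int(\sqrt{f_1}-\sqrt{f_2})^2d\lambda\big)^{1/2}$.

\begin{theorem}\label{thm:main}
Let $\bar X$ be a regular solution on $[0,T]$. Let $X$ be given by any impulse that is admissible on $[0,T]$, with initial data in $\D$. Then
\begin{equation*}
d(X(t),\bar X(t))\le C\,d(X(0),\bar X(0)),\qquad 0\le t\le T,
\end{equation*}
where $C$ depends only on $T$, on $\bar X$, and on an upper bound for the initial energy of $X$. In particular, for regular data every admissible impulse gives the regular solution on $[0,T^*)$.
\end{theorem}

\begin{proof}
We may assume that $d_0=d(X(0),\bar X(0))$ is finite. Then $H(t)-1\in L^2$ for all $t\le T$. Write $\tau=1/\bar H$ and $z=\tau H-1$. The measure
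\begin{equation*}
Q=\chi_\eta+(\tau^2H-2\tau)\,d\eta=\nu+q^2d\eta,\qquad q=\big|H^{-1/2}-\tau H^{1/2}\big|,
\end{equation*}
is nonnegative. We define the relative energy by
\begin{equation*}
\E=\frac12\norm{U-\bar U}^2+\frac12\norm{W-\bar W}^2+\int\bar P\,dQ .
\end{equation*}
Recall that $\bar P$ is bounded above and below by positive constants. Note that
\begin{equation*}
q=\big|H^{-1/2}-\bar H^{-1/2}\big|+\tau\big|H^{1/2}-\bar H^{1/2}\big|,
\end{equation*}
because the two differences have opposite signs. This gives $d_{\rm Hel}(\chi_\eta,\bar\chi_\eta)^2\le C\E$. Since $\nu_0$ is singular, it also gives $\E(0)\le Cd_0^2$. Furthermore, $\chi-\bar\chi$ and $H-\bar H$ have time derivatives $U-\bar U$ and $W-\bar W$. It therefore suffices to prove that $\E(t)\le Cd_0^2$.

Using $\bar W_t=\bar P\tau^2-1$, we write
\begin{equation*}
\E-E=-\int(U\bar U+W\bar W)\,d\eta+\int(\bar P-1)(\chi_\eta-d\eta)+\int\bar W_t(H-1)\,d\eta+\dots,
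\end{equation*}
where the dots stand for terms that depend only on $\bar X$. All pairings are well defined, since $\chi_\eta-d\eta$ is the sum of a finite measure and an $L^2$ function, and $\bar P-1\in B$. By \eqref{eq:Ibound},
\begin{equation*}
\int U\bar U\,d\eta=\int U_0\bar U\,d\eta+\int(I-t)\bar U_\eta\,d\eta .
\end{equation*}
The product rule, applied along each column, gives the increments
\begin{align*}
\Big[\int U\bar U\,d\eta\Big]_0^t&=-\int\!\!\int_0^t\bar W\tau^2(dI-ds)\,d\eta-\int_0^t\!\!\int U\bar P_\eta\,d\eta\,ds,\\
\Big[\int W\bar W\,d\eta\Big]_0^t&=\int\!\!\int_0^t\bar W(H^{-2}dI-ds)\,d\eta+\int_0^t\!\!\int W\bar W_t\,d\eta\,ds,\\
\Big[\int\bar W_t(H-1)\,d\eta\Big]_0^t&=\int_0^t\!\!\int\big(\bar W_{tt}(H-1)+\bar W_tW\big)\,d\eta\,ds .
\end{align*}
From $\chi_t=U$ we also get
\begin{equation*}
\Big[\int(\bar P-1)(\chi_\eta-d\eta)\Big]_0^t=\int_0^t\Big(\int\bar P_t(\chi_\eta-d\eta)-\int U\bar P_\eta\,d\eta\Big)ds .
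\end{equation*}
We combine these identities and insert $\bar W_{tt}=\bar P_t\tau^2-2\bar P\bar W\tau^3$. The result is
\begin{equation}\label{eq:rel}
\big[\E-E\big]_0^t=\int_0^t\!\!\int\bar P_t\,dQ\,ds+\int\mathcal R\,d\eta,
\end{equation}
where
\begin{equation*}
\mathcal R=\int_0^t\bar W\Big((2z+z^2)H^{-2}dI-2\bar P\tau^2z\,ds\Big).
\end{equation*}
Here the terms that depend only on $\bar X$ have cancelled, as one sees by taking $X=\bar X$.

It remains to estimate $\mathcal R$. Since $H$ need not be bounded, we truncate. Choose $\varphi\in C^1([-1,\infty))$, bounded together with its derivative, such that $\varphi(z)=2z+z^2$ for $z\le1$ and $0\le\varphi(z)\le2z+z^2$ for $z\ge1$. Then
\begin{equation*}
(2z+z^2)H^{-2}=\varphi(z)H^{-2}+\rho,\qquad 0\le\rho\le\tau^2,\qquad\rho=0\ \text{ if $z\le1$}.
\end{equation*}
As $H^{-2}dI=d(W-\bar W)+\bar P\tau^2ds$, we have
\begin{equation*}
\mathcal R=\int_0^t\bar W\varphi(z)\,d(W-\bar W)+\int_0^t\bar W\bar P\tau^2\big(\varphi(z)-2z\big)\,ds+\int_0^t\bar W\rho\,dI .
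\end{equation*}
Let $z^*=\sup_{s\le t}\abs z$, so that
\begin{equation*}
z^*\le C\Big(\abs{H_0-\bar H_0}+\int_0^t\abs{W-\bar W}\,ds\Big).
\end{equation*}
The second term of $\mathcal R$ is at most $C(z^*)^2$. So is the third, because $I\le C$ and the term vanishes unless $z^*>1$. In the first term we integrate by parts, using $\abs{\varphi(z)}\le C\abs z$ and $z_t=\tau(W-\bar W)-\tau\bar Wz$. Young's inequality then gives
\begin{equation*}
\mathcal R\le\frac14\abs{W-\bar W}^2(t)+C\Big(\abs{W_0-\bar W_0}^2+\abs{H_0-\bar H_0}^2+\int_0^t\abs{W-\bar W}^2ds\Big).
\end{equation*}
We insert this into \eqref{eq:rel}, and use $\abs{\bar P_t}\le C\bar P$ and $E(t)\le E(0)$. This yields
\begin{equation*}
\E(t)\le\frac12\E(t)+Cd_0^2+C\int_0^t\E(s)\,ds,
\end{equation*}
and Gronwall's inequality completes the proof.
\end{proof}

\begin{remark}
For regular data, $T^*$ is the first time at which a column dries. Indeed, if $T^*<\infty$ and $S_{T^*}$ were empty, then Step 3 would bound $H$ from below on $[0,T^*]\times\Real$, contrary to Lemma \ref{lem:regular}. So, in contrast to the HS and CH equations, there is no wave breaking as long as the depth stays positive. Since $H\ge H_0+tW_0-t^2/2$, the regular solution lasts at least for the shortest time of free fall:
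\begin{equation*}
T^*\ge\inf_\eta\Big(W_0+\sqrt{W_0^2+2H_0}\Big).
\end{equation*}
\end{remark}

\begin{remark}
The proof of Theorem \ref{thm:existence} shows how energy is lost. The only part of the energy that can concentrate is $\frac12(W^n)_+^2$, and it does so on the dry columns. Physically, a vanishing amount of water is thrown upward at a diverging speed. In the conservative HS flow of \cite{CGH}, concentrated energy is given back to the solution. Here it is not, because $W_t\ge-1$.
\end{remark}

\begin{remark}
Two restrictions should be noted. The continuity of the data on their wet set is used in Step 3, where it confines $\nu$ to a closed null set. We do not know whether Theorem \ref{thm:existence} holds for data that are merely measurable. In Theorem \ref{thm:main} one of the two solutions has to be regular, so that, unlike the metric in \cite{CGH}, $d$ is not shown to control two arbitrary weak solutions.
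\end{remark}

\begin{thebibliography}{99}

\bibitem{AL}
B.~Alvarez-Samaniego and D.~Lannes, Large time existence for 3D water-waves and asymptotics, Invent. Math. 171 (2008) 485--541.

\bibitem{BG}
H.~Bae and R.~Granero-Belinch\'on, Singularity formation for the Serre--Green--Naghdi equations and applications to $abcd$-Boussinesq systems, arXiv:2001.11937.

\bibitem{BGSW}
Y.~Brenier, W.~Gangbo, G.~Savar\'e, and M.~Westdickenberg, Sticky particle dynamics with interactions, J. Math. Pures Appl. 99 (2013) 577--617.

\bibitem{BC1}
A.~Bressan and A.~Constantin, Global solutions of the Hunter--Saxton equation, SIAM J. Math. Anal. 37 (2005) 996--1026.

\bibitem{BC2}
A.~Bressan and A.~Constantin, Global conservative solutions of the Camassa--Holm equation, Arch. Ration. Mech. Anal. 183 (2007) 215--239.

\bibitem{BHR}
A.~Bressan, H.~Holden, and X.~Raynaud, Lipschitz metric for the Hunter--Saxton equation, J. Math. Pures Appl. 94 (2010) 68--92.

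\bibitem{BMSS}
M.-O. Bristeau, A.~Mangeney, J.~Sainte-Marie, and N.~Seguin, An energy-consistent depth-averaged Euler system: derivation and properties, Discrete Contin. Dyn. Syst. Ser. B 20 (2015) 961--988.

\bibitem{CGH}
J.~A. Carrillo, K.~Grunert, and H.~Holden, A Lipschitz metric for the Hunter--Saxton equation, Comm. Partial Differential Equations 44 (2019) 309--334; arXiv:1612.02961.

\bibitem{CGH2}
J.~A. Carrillo, K.~Grunert, and H.~Holden, A Lipschitz metric for the Camassa--Holm equation, Forum Math. Sigma 8 (2020) e27.

\bibitem{CL}
A.~Constantin and D.~Lannes, The hydrodynamical relevance of the Camassa--Holm and Degasperis--Procesi equations, Arch. Ration. Mech. Anal. 192 (2009) 165--186.

\bibitem{Daf}
C.~M. Dafermos, The second law of thermodynamics and stability, Arch. Rational Mech. Anal. 70 (1979) 167--179.

\bibitem{GNST}
S.~Gavrilyuk, B.~Nkonga, K.-M. Shyue, and L.~Truskinovsky, Stationary shock-like transition fronts in dispersive systems, Nonlinearity 33 (2020) 5477--5509.

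\bibitem{GN}
A.~E. Green and P.~M. Naghdi, A derivation of equations for wave propagation in water of variable depth, J. Fluid Mech. 78 (1976) 237--246.

\bibitem{Gue}
B.~Guelmame, Global weak solutions of the Serre--Green--Naghdi equations with surface tension, arXiv:2403.02214.

\bibitem{HR}
H.~Holden and X.~Raynaud, Global conservative solutions of the Camassa--Holm equation---a Lagrangian point of view, Comm. Partial Differential Equations 32 (2007) 1511--1549.

\bibitem{Inci}
H.~Inci, On a Lagrangian formulation of the 1D Green--Naghdi system, arXiv:2111.06192.

\bibitem{Isr}
S.~Israwi, Large time existence for 1D Green--Naghdi equations, Nonlinear Anal. 74 (2011) 81--93.

\bibitem{Kaz}
D.~Kazerani, Global existence for small data of the viscous Green--Naghdi type equations, J. Differential Equations 261 (2016) 762--796.

\bibitem{LM}
D.~Lannes and G.~M\'etivier, The shoreline problem for the one-dimensional shallow water and Green--Naghdi equations, J. \'Ec. polytech. Math. 5 (2018) 455--518.

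\bibitem{Li}
Y.~A. Li, A shallow-water approximation to the full water wave problem, Comm. Pure Appl. Math. 59 (2006) 1225--1285.

\bibitem{LSSW}
P.~Liu, J.-C. Saut, S.~Sun, and Y.~Wang, Refined wave breaking for the one-dimensional nonlinear shallow water equations, arXiv:2602.21561.

\bibitem{MS}
J.~Miles and R.~Salmon, Weakly dispersive nonlinear gravity waves, J. Fluid Mech. 157 (1985) 519--531.

\bibitem{NS}
L.~Natile and G.~Savar\'e, A Wasserstein approach to the one-dimensional sticky particle system, SIAM J. Math. Anal. 41 (2009) 1340--1365.

\bibitem{Sch}
M.~Schatzman, A class of nonlinear differential equations of second order in time, Nonlinear Anal. 2 (1978) 355--373.

\bibitem{Serre}
F.~Serre, Contribution \`a l'\'etude des \'ecoulements permanents et variables dans les canaux, La Houille Blanche 8 (1953) 830--872.

\end{thebibliography}
\end{document}
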